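# Entropic Martingale Optimal Transport: Regularity up to the Final Time in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Among continuous martingales with prescribed initial and final laws, entropic martingale transport selects the one of least specific relative entropy with respect to Brownian motion. The optimality conditions couple a parabolic Monge–Ampère equation with a Fokker–Planck equation. The final datum of the first equation is unknown, and the cost does not bound the volatility. We prove an analogue of Caffarelli's regularity theorem for this problem, in every dimension, for every irreducible pair of marginals whose final law is log-concave. The optimal martingale is a diffusion whose matrix is positive definite and locally Hölder continuous up to and including the final time. It is smooth wherever the final density is smooth. No smallness or ellipticity is assumed. The proof rests on a differential Harnack inequality of Perelman type: up to a universal correction, the log-density is a submartingale along the optimal paths.

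**Keywords:** Martingale Optimal Transport, Specific Relative Entropy, Monge–Ampère Equation, Differential Harnack Inequality, Regularity

### Notations

Time is $t\in[0,T]$, the remaining time is $s=T-t$, and space is $x\in\mathbb R^d$. Repeated indices are summed, and $v_i,v_{ij},\dots$ are space derivatives. For symmetric matrices $\alpha\ge0$ and $a>0$,
$$D(\alpha|a)=\operatorname{tr}(a^{-1}\alpha)-d-\log\det(a^{-1}\alpha)\in[0,\infty].$$
In $\langle\cdot,\cdot\rangle_a$ and $|\cdot|_a$ all indices are contracted with $a$, so that $|\nabla w|_a^2=a^{ij}w_iw_j$. For non-integer $\gamma$, $H^\gamma=C^{\gamma/2,\gamma}$ is the parabolic Hölder space. Throughout, $\beta\in(0,1)$, and the constant $C$ may change from line to line.

## 1 Introduction

For the quadratic cost, two theorems underlie the use of optimal transport in PDE and numerics. Brenier's theorem describes the optimizer through a convex potential. Caffarelli's theorem [1] says that this potential is as regular as the densities allow, provided the target is convex.

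Semi-martingale optimal transport [2] also controls the diffusion coefficient, and is used to calibrate volatility models [3]. Benamou, Chazareix, Hoffmann, Loeper and Vialard [4] regularize it by Gantert's specific relative entropy [5], which leads to a Sinkhorn algorithm (see also [6]). Their convergence theorem imposes upper and lower bounds on the diffusion coefficient. Their computations drop these bounds and penalize the drift so strongly that the process is close to a martingale. This raises the counterpart of Caffarelli's question: does the entropy alone produce a bounded, non-degenerate and smooth volatility?

The difficulty lies at the final time. The equation for the potential is regularizing as one moves away from $T$. At $T$, however, the potential is a Lagrange multiplier, known only to be convex. It is tied to the data only through the final value of a Fokker–Planck equation whose coefficients it determines.

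Theorem 1, in Section 3.1, answers the question for log-concave final laws in every dimension. The proof, in Section 3.2, has three ingredients.

1. The density $\rho$ satisfies $(\partial_t+a^{ij}\partial_{ij})\log\rho\ge-9d/(2t)$, whatever the marginals are.
2. At time $T$, this becomes an elliptic inequality for $\rho\det a$. Log-concavity turns it into a bound.
3. The quantity $t^{9d/4}\rho\sqrt{\det a}$ increases in time at each point. Once it is bounded, the solution is nearly flat at most small scales, and we upgrade this to Hölder estimates.

The auxiliary results are proved in the Appendix.

The closest works are the following. For win-martingales, whose final law is carried by the vertices of a simplex, the optimizer is described in [7, 8]; see also [9]. Cont [10] proves verification and Legendre duality results for the same system, under regularity assumptions. Buet-Golfouse, Després, Kazeykina and Ren [11] invert the linearized terminal map for uniformly elliptic problems on the torus. Their convergence theorem assumes that a smooth optimal potential exists. For the Bass and Schrödinger–Bass costs, an explicit transformation to the heat equation is available [12, 13]; we know of none here. We are not aware of an earlier theorem giving regularity at the final time for this class of marginals.

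Several tools are borrowed. Identity (A.3) is Perelman's formula [14] for the Kähler–Ricci flow, written in real coordinates. Estimates derived from it for all positive conjugate heat solutions appear in [15, 16]. The third derivative computation is Calabi's [17]; see [18] for the parabolic case. Maximum principles for the reciprocal of a Hessian determinant are standard for fourth order equations [19]. We also use sliding barriers as in [20], the scaling method of [21], and the Lasry–Lions monotonicity identity [22].

## 2 Background

### 2.1 Martingale transport with specific relative entropy

Let $\mathcal M(\mu,\nu)$ be the set of continuous martingales on $[0,T]$, on arbitrary filtered spaces, such that $X_0\sim\mu$, $X_T\sim\nu$ and $d\langle X\rangle_t=2\alpha_t\,dt$. We consider
$$\inf_{X\in\mathcal M(\mu,\nu)}\mathcal S(X),\qquad \mathcal S(X)=\mathbb E\int_0^T D(\alpha_t|I)\,dt.\tag{$\mathcal V$}$$
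For $T=1/2$, after doubling the clock, $\mathcal S$ is the specific relative entropy functional of [4]. With $\mathcal E(X)=\mathbb E\int_0^T\log\det\alpha_t\,dt$, we have
$$\mathcal S(X)=\tfrac12\big(\mathbb E|X_T|^2-\mathbb E|X_0|^2\big)-dT-\mathcal E(X).\tag{1}$$
Any other constant reference covariance therefore gives the same minimizers.

**Hypothesis H1.** The law $\nu$ has a density $e^{-V}$, where $V:\mathbb R^d\to(-\infty,\infty]$ is convex. We write $\Omega$ for the interior of $\{V<\infty\}$.

**Hypothesis H2.** The pair $(\mu,\nu)$ is irreducible. That is, there are $\xi\sim\mu$ and $\zeta\sim\nu$ with $\mathbb E[\zeta|\xi]=\xi$ whose conditional laws $\pi_x$ satisfy $\nu\ll\pi_x$ for $\mu$-a.e. $x$.

See [12, Appendix D] for equivalent forms of H2. It holds, for instance, when $\mu$ is dominated in convex order by a strict contraction of $\nu$ about its mean. In particular it holds when $\mu$ is the Dirac mass at that mean.

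### 2.2 The optimality system

The formal optimality conditions of $(\mathcal V)$ are
$$\partial_tv+\log\det D^2v=0,\qquad \partial_t\rho=\partial_{ij}(a^{ij}\rho),\qquad a=(D^2v)^{-1}.\tag{2}$$
We use the notation
$$A=D^2v,\quad F=\log\det A,\quad L=a^{ij}\partial_{ij},\quad \mathcal A=\partial_t+L,\quad\varphi=v(T,\cdot),$$
$$\ell=\log\rho,\quad k=\rho\det a=e^{-f},\quad \psi=\ell-\tfrac12F,\quad P=\mathcal A\ell.$$
Differentiating the first equation gives $\mathcal Av_i=0$, $\mathcal AF=0$ and $\partial_tA=-D^2F$. The cofactor matrix $e^Fa$ is divergence free, so the second equation reads
$$\partial_t\ell=\frac{Lk}{k}=-Lf+|\nabla f|_a^2.\tag{3}$$
Since $F=f+\ell$, it follows that
$$\partial_t\psi=\tfrac12\big(P+|\nabla f|_a^2\big)=L\psi+\big|\nabla\psi-\tfrac12\nabla F\big|_a^2.\tag{4}$$

A *periodic solution* is a smooth solution of (2) in which $A>0$ and $\rho>0$ are periodic with respect to a cube $Q$ centred at $0$. Here $v$ is defined for $t\le T$, and $\rho$ for $0<t\le T$.

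Let $\varphi=\frac\Lambda2|x|^2+u$, with $u\in C^{4,\beta}$ periodic and $D^2\varphi>0$. The first equation in (2) then has a unique solution with $v-\frac\Lambda2|x|^2$ periodic, since it is the Kähler–Ricci flow on a flat complex torus [23]. This solution is of class $H^{4+\beta}$ and is smooth for $t<T$. It is smooth up to $T$ when $u$ is smooth. Given an initial law, the periodized density of
$$dX_t=\sqrt{2a(t,X_t)}\,dB_t\tag{5}$$
solves the second equation.

The system is affine invariant. To *rescale at* a point $(s_0,x_0)$, where $A$, $F$, $\ell$ take the values $A_0$, $F_0$, $\ell_0$, put
$$s=s_0\sigma,\qquad x=x_0+Ez,\qquad E=\sqrt{s_0}\,A_0^{-1/2},$$
$$\tilde v=s_0^{-1}v-\sigma F_0-\text{affine}(z),\qquad\tilde\ell=\ell-\ell_0.$$
The rescaled pair solves (2). At $(\sigma,z)=(1,0)$ we have $\tilde A=I$ and $\tilde F=\tilde\ell=\tilde\psi=0$. The affine function is chosen so that $\tilde v$ and $\nabla\tilde v$ also vanish there. Moreover $\tilde P=s_0P$.

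We use without further comment the linear parabolic theory (Schauder and $L^p$ estimates, Harnack's inequality, the strong maximum principle) [24]. We also use uniqueness and stability for martingale problems with continuous, positive definite coefficients [25].

## 3 Regularity of the optimal martingale

### 3.1 Main result

**Theorem 1.** *Assume H1 and H2. There is a continuous function $v$ on $[0,T]\times\Omega$, smooth for $t<T$ and solving $\partial_tv+\log\det D^2v=0$, whose Hessian is continuous and positive definite on all of $[0,T]\times\Omega$. The matrix $a=(D^2v)^{-1}$ has the following properties.*

*i) For every $\beta<1$, $a\in H^\beta_{\rm loc}([0,T]\times\Omega)$. If $V\in C^{j,\beta}_{\rm loc}(O)$ for an open set $O\subset\Omega$ and some $j\ge1$, then $a\in H^{j+\beta}_{\rm loc}([0,T]\times O)$. In particular $a$ is smooth up to time $T$ wherever $V$ is smooth.*

*ii) The solution $X$ of (5) with $X_0\sim\mu$ stays in $\Omega$ and belongs to $\mathcal M(\mu,\nu)$. Every $X'\in\mathcal M(\mu,\nu)$ of finite cost satisfies*
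$$\mathcal S(X)+\mathbb E\int_0^TD\big(\alpha'_t\,|\,a(t,X'_t)\big)\,dt\le\mathcal S(X').\tag{6}$$
*Hence $X$ minimizes $(\mathcal V)$, and it is the only minimizer in law when the value is finite. The value is finite if $\mu$ has compact support in $\Omega$.*

*iii) For $0<t<T$ and $x\in\Omega$, the density $\rho$ of $X_t$ satisfies*
$$\mathcal A\log\rho\ge-\frac{9d}{2t},\qquad \rho(t,x)\le\Big(\frac Tt\Big)^{9d/2}e^{-V(x)}.$$
*Moreover $\det a(T,\cdot)\le C(1+|V|)e^{V}$ on $\Omega$, where $C$ depends only on $\nu$ and $T$.*

**Remark 1.** Hypothesis H2 is necessary, because a diffusion as in i) and ii) has positive transition densities in $\Omega$. The dependence on the regularity of $V$ cannot be removed either. The proof shows that $\log\det a(T,\cdot)-2V$ is always locally $C^{1,\beta}$, so $a(T,\cdot)$ is not $C^1$ where $V$ is not.

**Remark 2.** Log-concavity plays a role similar to that of the convex target in [1]. We do not know whether it can be replaced by smoothness and positivity in every dimension. We also do not treat a controlled drift.

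### 3.2 Proof of the theorem

We first state five auxiliary results. Their proofs are in the Appendix.

**Lemma 2 (Curvature bounds).** *Every periodic solution satisfies the following.*

*i) $|D^3v|_a^2\le2d/s$ and $|\nabla F|_a^2\le 2d/s$.*

*ii) There is $c=c(d)>0$ such that, after rescaling at any point with $s_0>0$, we have $\frac12I\le\tilde A\le2I$ on $\{|\sigma-1|\le c,\ |z|\le c\}$. On this set all derivatives of $\tilde A$ are bounded in terms of $d$ and their order. In particular $|D^2F|_a+|\partial_tF|\le C/s$.*

*iii) Let $O$ be open and connected. Suppose that $|v|\le M$ on $[0,T]\times O$, and that $\int_K\rho(T/4,\cdot)\ge\frac12$ for a compact set $K\subset O$. Then $A$, $a$ and their derivatives are locally bounded in $[0,T)\times O$, and $\ell(T/2,\cdot)$ is locally bounded below in $O$. The bounds do not otherwise depend on the solution.*

**Proposition 3 (Differential Harnack inequality).** *Every periodic solution satisfies $P\ge-9d/(2t)$. Consequently $\Psi=\psi+\frac{9d}4\log t$ is nondecreasing in $t$, and*
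$$\frac{Lk}{k}+L\ell\ge-\frac{9d}{2T}\qquad\text{at }t=T.\tag{7}$$

**Proposition 4 (Estimate up to the final time).** *Suppose that, on an open set $O$, a periodic solution satisfies*

*(a) $M^{-1}I\le A(T/2,\cdot)\le MI$,*

*(b) $\psi(T/2,\cdot)\ge-M$ and $\psi(T,\cdot)\le M$,*

*(c) $|\nabla\ell(T,\cdot)|\le M$ and $L\ell(T,\cdot)\le M$.*

*Let $K\subset O$ be compact and $\beta<1$. Then, on $[3T/4,T]\times K$,*
$$\|A\|_{H^\beta}+\|a\|_{H^\beta}+\|\psi\|_{H^\beta}\le C,\qquad|\nabla F|+|\nabla\psi|\le Cs^{(\beta-1)/2}.\tag{8}$$
*The constant depends only on $d,T,M,\beta,O,K$, and not on the period.*

**Lemma 5 (Higher regularity).** *Let $(v,\rho)$ solve (2) on $[3T/4,T]\times O$, be smooth for $t<T$, and satisfy (8) locally for every $\beta<1$. Then $\psi\in H^{1+\beta}_{\rm loc}$. If $\ell(T,\cdot)\in C^{j,\beta}_{\rm loc}$ with $j\ge1$, then $A\in H^{j+\beta}_{\rm loc}$. These statements hold on $(3T/4,T]\times O$, with estimates.*

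**Proposition 6 (A penalized periodic problem).** *Let $m,\theta>0$, and let $g$ be smooth and periodic with $D^2g<mI$. Put $W=g-\frac m2|x|^2$. For every initial law there is a periodic solution issued from it such that $\theta\varphi-\frac m2|x|^2$ is periodic and*
$$\ell(T,\cdot)=W+\theta\varphi.$$

**Main steps of the proof.** We approximate $(\mathcal V)$ by the problems of Proposition 6 and verify the hypotheses of Proposition 4 uniformly. We may assume that $\nu$ has mean $0$, so that $0\in\Omega$, and that $V$ is lower semicontinuous. Since $e^{-V}$ is integrable, $V\ge c_0|x|-C_0$ for some $c_0>0$.

**Step 0: approximation of the marginals.** For $n\ge c_0$, let $V_n$ be the inf-convolution of $V$ with $n|\cdot|$, and let $Q_n=[-2n,2n)^d$. Put
$$U_n=\max\{V_n,\ b_n(|x|^2-n^2)-C_0\},$$
with $b_n$ so large that the second function is the larger one near $\partial Q_n$. Note that $U_n=V_n$ for $|x|\le n$.

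Fix $m_n>\max(2b_n,c_0)$. The periodic extension of $\frac{m_n}2|x|^2-U_n$ from $Q_n$ has only concave kinks across $\partial Q_n$. Its Hessian is therefore at most $m_nI$ in the sense of distributions. Mollify it, multiply it by a factor slightly below one, and add a normalizing constant. This gives a smooth periodic $g_n$ with $D^2g_n<m_nI$ such that, for $W_n=g_n-\frac{m_n}2|x|^2$,
$$\nu_n=e^{W_n}\mathbf 1_{Q_n}\ \text{is a probability density},\qquad\sup_{Q_n}|W_n+U_n|\to0.$$
Thus $W_n$ is concave, $W_n\le C-c_0|x|$ on $Q_n$, and $W_n\to-V$ locally uniformly in $\Omega$. By dominated convergence, $\int(1+|x|^4)|\nu_n-\nu|\to0$.

Take $(\xi,\zeta)$ from H2 and let $r\in[\frac12,1]$. Tossing an independent coin, let $\zeta^r$ equal $\zeta$ with probability $r$, and otherwise an independent variable of law $\nu$. Then $\zeta^r\sim\nu$ and $\mathbb E[\zeta^r|\xi]=r\xi$. Couple $\zeta_n\sim\nu_n$ maximally with $\zeta^r$, and put $\xi_n=\mathbb E[\zeta_n|\xi]$. Uniformly in $r$, we have $\mathbb P(\zeta_n\ne\zeta^r)\to0$ and $\xi_n-r\xi\to0$ in $L^2$.

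**Step 1: the approximate martingales.** Apply Proposition 6 to $g_n$, $m_n$, a parameter $\theta\le1$, and the law of $\xi_n$. Let $X$ solve (5) in $\mathbb R^d$.

The process $\nabla v(t,X_t)$ is a martingale, and the trace of its covariation with $X$ is $2\operatorname{tr}(aA)\,dt=2d\,dt$. By convexity,
$$\mathbb E\varphi(X_T)-\mathbb E\varphi(X_0)\le\mathbb E\big[\nabla\varphi(X_T)\cdot(X_T-X_0)\big]=2dT.\tag{9}$$

Let $\bar X$ be the representative of $X_T$ in $Q_n$. Its law is $e^{\theta\varphi}\nu_n$, and $|\bar X|\le|X_T|$. Put $\Delta=\mathbb E[\varphi(\zeta_n)-\varphi(\xi_n)]\ge0$. Then (9) reads
$$\frac1\theta\int\theta\varphi\,(e^{\theta\varphi}-1)\,d\nu_n+\frac{m_n}{2\theta}\,\mathbb E\big(|X_T|^2-|\bar X|^2\big)+\Delta\le2dT.\tag{10}$$
All three terms are nonnegative.

The function $\theta\varphi-\frac{m_n}2|x|^2$ is periodic and semiconvex. Hence $\theta\varphi$ is Lipschitz on $Q_n$, with a constant depending only on $n$. By (10) we may choose $\theta=\theta_n\le1/n$, independently of $r$, so that
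$$\sup_{Q_n}|\theta_n\varphi|\le\frac1n,\qquad\mathbb E\big(|X_T|^2-|\bar X|^2\big)\le\frac1n.$$
If $X_T\neq\bar X$ and $\bar X$ is at distance at least one from $\partial Q_n$, then $|X_T|^2-|\bar X|^2\ge1$. It follows that the law of $X_T$ tends to $\nu$ in total variation, with convergence of second moments.

In Steps 2 to 5 we consider any sequence of these solutions with $n\to\infty$ and $r_n\to r\in[\frac12,1]$. We denote them by $v_n,\rho_n,X^n$.

**Step 2: confinement.** For every $\eta>0$ there is a compact set $K\subset\Omega$ such that
$$\limsup_n\mathbb P(X^n\text{ is not contained in }K)\le\eta.\tag{11}$$
Doob's inequality controls $\sup_t|X^n_t|$. If $\Omega\neq\mathbb R^d$, let $\gamma$ be the minimum of $1$ and the signed distance to $\partial\Omega$, counted positive inside. This function is concave and Lipschitz.

Let $\tau$ be the first time that $\gamma(X^n)\le\varepsilon$. Optional stopping gives $\mathbb E[\gamma(X^n_T);\tau\le T]\le\varepsilon$. The expectation of the negative part of $\gamma(X^n_T)$ tends to zero. Therefore
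$$\limsup_n\mathbb P(\tau\le T)\le\sqrt\varepsilon+\nu(\gamma<\sqrt\varepsilon),$$
which proves (11).

**Step 3: bounds on the potential.** Let $K\subset\Omega$ be a compact neighbourhood of $0$. Every closed half-space meeting $K$ has $\nu$-measure at least some $c'>0$.

Let $p(x,\cdot)>0$ be the density of the absolutely continuous part of $\pi_x$ with respect to $\nu$. For small $\varepsilon$, the event $\nu\{p(\xi,\cdot)<\varepsilon\}\le c'/2$ has probability at least $3/4$. Hence, for large $n$ and with probability at least $1/2$, the conditional law of $\zeta_n$ given $\xi$ assigns mass at least $\varepsilon c'/8$ to each of these half-spaces.

Let $l$ be the tangent plane of $\varphi_n$ at $\xi_n$. By (10),
$$\mathbb E[(\varphi_n-l)(\zeta_n)]=\Delta\le2dT.\tag{12}$$
A convex function is at least its value at $y$ on some closed half-space containing $y$. So, for some value of $\xi$, we have $0\le\varphi_n-l\le C_K$ on $K$.

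Subtract from $v_n$ the tangent plane of $\varphi_n$ at $0$, and call the result $\hat v_n$. Then $\hat\varphi_n\ge0$, and $\hat\varphi_n$ is locally bounded in $\Omega$, uniformly in $n$.

For an upper bound at earlier times, consider on the cube $|z|_\infty<\varepsilon$ the function
$$b(s,z)=-2s\sum_i\log\cos\frac{\pi z_i}{2\varepsilon}+ds\Big(\log\frac{\pi^2s}{2\varepsilon^2}-1\Big).$$
It solves $\partial_sb=\log\det D^2b$ and is infinite on the boundary of the cube for $s>0$. Comparing with $b(s+\delta,\cdot)$ and letting $\delta\to0$ gives
$$\hat v_n(t,x)\le\sup_{|y-x|_\infty\le\varepsilon}\hat\varphi_n(y)+C_\varepsilon.\tag{13}$$

For a lower bound, note that $\mathcal A\hat v_n=d+\log\det a_n\le\operatorname{tr}a_n$. Since $\hat\varphi_n\ge0$, for every compact $K$ we get
$$\mathbb E[\hat v_n(t,X^n_t);X^n_t\in K]\ge-\tfrac12\mathbb E|X^n_T|^2\ge-C.$$
By (11), $\hat v_n(t,\cdot)\ge-C$ at some point of a fixed compact subset of $\Omega$. Together with (13) and convexity, this bounds $\hat v_n$ locally, uniformly in $n$ and $t$.

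Lemma 2 iii) and (11) now give (a) and the first half of (b), locally in $\Omega$.

**Step 4: the determinant at the final time.** Put $\chi=\frac{c_0}2\sqrt{1+|x|^2}$ and $G=M_0-W_n-\chi$. Choose $M_0$, independent of $n$, so that $G\ge1$ on $Q_n$.

If $y$ is a lattice translate of $x\in Q_n$, then $|y|\ge|x|$ and
$$G(y)-G(x)\ge\Big(\frac{m_n}2-\frac{c_0}4\Big)\big(|y|^2-|x|^2\big)\ge0.$$
Since $k_n(T,\cdot)$ is periodic, $k_n(T,\cdot)/G$ attains its maximum over $\mathbb R^d$ at a point of $\overline{Q_n}$. At that point $Lk_n/k_n\le LG/G$.

We have $L\ell_n(T,\cdot)=LW_n+\theta_nd$, so (7) gives, at the same point,
$$L\chi\le CG+(G-1)LW_n\le CG.$$
The last inequality uses the concavity of $W_n$.

By the arithmetic–geometric mean inequality, $L\chi\ge d(\det a_n\det D^2\chi)^{1/d}$. Hence $\det a_n\le CG^d(1+|x|)^{d+2}$ at the maximum point, and there
$$\frac{k_n}G\le Ce^{W_n}G^{d-1}(1+|x|)^{d+2}\le C.$$
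Here we used $G\le M_0-W_n$ and $c_0|x|\le C-W_n$. We conclude that
$$k_n(T,\cdot)\le C(M_0-W_n)\quad\text{on }Q_n.\tag{14}$$
Since $2\psi=\ell+\log k$, the second half of (b) holds locally in $\Omega$.

**Step 5: passage to the limit.** The concave functions $W_n$ and the convex functions $\theta_n\varphi_n$ converge locally uniformly in $\Omega$, and $L\ell_n(T,\cdot)\le d$. So (c) holds locally, and Proposition 4 applies.

Next apply Itô's formula and Proposition 3 to the diffusion started at $(t,x)$. By the concavity of $W_n$ and the analogue of (9) on $[t,T]$,
$$\ell_n(t,x)\le\mathbb E_{t,x}\,\ell_n(T,X^n_T)+\tfrac{9d}2\log\tfrac Tt\le W_n(x)+\theta_n\varphi_n(x)+2dT\theta_n+\tfrac{9d}2\log\tfrac Tt.\tag{15}$$
Harnack's inequality and (11) bound $\ell_n$ locally from below for $0<t<T$.

Along a subsequence, $\hat v_n\to v$ and $a_n\to a$ locally uniformly on $[0,T]\times\Omega$. Also $\rho_n\to\rho$ locally uniformly on $(0,T]\times\Omega$. The convergence is smooth for $0<t<T$. The limit solves (2), satisfies (8), and has $\ell(T,\cdot)=-V$. Lemma 5 gives i) and Remark 1. Proposition 3, (14) and (15) give the inequalities in iii).

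By stability of martingale problems, localized by (11), the solution $X$ of (5) started from the law of $r\xi$ stays in $\Omega$, and $X^n\to X$ in law. The second moments are bounded, so $X$ is a martingale. Its marginal densities are $\rho(t,\cdot)$, and $X_T\sim\nu$.

**Last step: optimality.** First keep $r<1$ fixed, and write $v^r,\varphi^r,a^r,X^r$ for a limit obtained above.

Fatou's lemma in (12), on the event where $\zeta^r$ is independent of $\xi$, shows that $\varphi^r\in L^1(\nu)$. Moreover, for $x\in\Omega$,
$$-C(1+|x|)\le v^r(t,rx)\le\varphi^r(x)+C_r.\tag{16}$$
The lower bound follows from convexity, and in fact $v^r(t,y)\ge-C(1+|y|)$ on all of $\Omega$. The upper bound follows from (13) and the inequality
$$\hat\varphi_n(rx+z)\le r\hat\varphi_n(x)+(1-r)\hat\varphi_n\big(z/(1-r)\big).$$

The local martingale $v^r(t,X^r_t)-\int_0^t(d+\log\det a^r)\,dt'$ has an integrable initial value. It is bounded below by an integrable variable, because $d+\log\det a^r\le\operatorname{tr}a^r$. It is therefore a supermartingale, and
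$$\int\varphi^r\,d\nu-dT-\mathcal E(X^r)\le\mathbb E\,v^r(0,r\xi).\tag{17}$$

Let $X'\in\mathcal M(\mu,\nu)$ have finite cost. Its paths lie in $\overline\Omega$, so those of $rX'$ lie in $\Omega$. For a stopping time $\tau\le T$ we have $X'_\tau=\mathbb E[X'_T|\mathcal F_\tau]\in\Omega$. By (16) and Jensen's inequality, the variables $v^r(\tau,rX'_\tau)$ are uniformly integrable. Itô's formula gives
$$\mathbb E\varphi^r(rX'_T)=\mathbb E\,v^r(0,r\xi)+dT+2dT\log r+\mathcal E(X')+\mathbb E\int_0^TD\big(r^2\alpha'_t\,|\,a^r(t,rX'_t)\big)dt.$$
The left side is at most $\int\varphi^r\,d\nu$, since $\varphi^r\ge0=\varphi^r(0)$. Combining this with (17) and (1), we obtain
$$\mathcal S(X^r)+\mathbb E\int_0^TD\big(r^2\alpha'_t\,|\,a^r(t,rX'_t)\big)dt\le\mathcal S(X')+o(1)\qquad(r\to1).\tag{18}$$

Now take $r_j\uparrow1$. For each $j$ choose $n_j\ge j$ so that the approximate solution with parameters $(n_j,r_j)$ is within $1/j$ of $(a^{r_j},X^{r_j})$. Distances are measured in metrics for local uniform convergence and for convergence in law.

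Steps 2 to 5 apply to this diagonal sequence, with $r=1$. They produce $v$, $a$ and $X\in\mathcal M(\mu,\nu)$ satisfying i) and iii). Along a subsequence, $a^{r_j}\to a$ and $X^{r_j}\to X$. Fatou's lemma in (18) gives (6).

If $\mathcal S(X')=\mathcal S(X)<\infty$, then (6) forces $\alpha'_t=a(t,X'_t)$ almost everywhere. So $X'$ and $X$ have the same law.

Finally, if $\mu$ has compact support in $\Omega$, then $v(0,\cdot)$ is bounded on that support. The supermartingale argument for (17) then applies with $r=1$ and gives $\mathcal E(X)>-\infty$. ∎

## Appendix

Pointwise computations are made in linear coordinates in which $A=I$ at the point considered.

### A.1 Proof of Lemma 2 [Curvature bounds]

**i)** Put $Z_{ij}=v_{ipq}v_{jpq}$. We have
$$\partial_la^{ij}=-v_{ijl},\qquad La=Z-D^2F,\qquad\partial_ta=D^2F.$$
For a function $w$, let $(N_w)_{ij}=v_{ijl}a^{lp}w_p$. Then $Z(\nabla w,\nabla w)=|N_w|^2$ and $Lw_i=\partial_i(Lw)+v_{ipq}w_{pq}$. Expanding $L(a^{ij}w_iw_j)$ gives
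$$L|\nabla w|_a^2-2\langle\nabla w,\nabla Lw\rangle=-D^2F(\nabla w,\nabla w)+|D^2w|^2+|D^2w-N_w|^2.\tag{A.1}$$
Take $w=F$. Since $\partial_tF=-LF$ and $\operatorname{tr}N_F=|\nabla F|^2$,
$$\mathcal A|\nabla F|_a^2=|D^2F|^2+|D^2F-N_F|^2\ge\tfrac12|N_F|^2\ge\tfrac1{2d}|\nabla F|^4.$$

Next let $S=|D^3v|_a^2=\operatorname{tr}Z$. Define
$$R_{ijlm}=v_{ijp}v_{lmp}+v_{ilp}v_{jmp}+v_{imp}v_{jlp},\qquad Y=v_{ijp}v_{lmp}v_{ilq}v_{jmq}.$$
Then $|R|^2=3|Z|^2+6Y$, and $Y\le|Z|^2$ by the Cauchy–Schwarz inequality. Differentiating the equation three times gives
$$\mathcal Av_{ijl}=v_{pqi}v_{pqjl}+v_{pqj}v_{pqil}+v_{pql}v_{pqij}-2v_{ipq}v_{jqm}v_{lmp}.$$
We also have $\mathcal Aa=Z$.

Apply $\mathcal A$ to $S=a^{ip}a^{jq}a^{lm}v_{ijl}v_{pqm}$. The terms in which $\mathcal A$ falls on a single factor contribute $2\langle D^4v,R\rangle-4Y+3|Z|^2$. The cross terms contribute $2|D^4v|^2-4\langle D^4v,R\rangle+6Y$. Hence
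$$\mathcal AS=2\big|D^4v-\tfrac12R\big|^2+\tfrac32|Z|^2-Y\ge\tfrac12|Z|^2\ge\tfrac1{2d}S^2.$$

Both $S$ and $|\nabla F|_a^2$ are periodic subsolutions of $\partial_sy=Ly-y^2/(2d)$. Comparison with the solution $2d/s$ proves i).

**ii)** For $\sigma\ge\frac12$, part i) gives $|D^3\tilde v(e,e',e')|\le C\tilde A(e,e)^{1/2}\tilde A(e',e')$. Integrate this along segments. Whenever $\frac23I\le\tilde A(\sigma,0)\le\frac32I$, we get $\frac12I\le\tilde A(\sigma,\cdot)\le2I$ on a ball whose radius depends only on $d$.

On this ball $D^3\tilde v$ and $\partial_\sigma\nabla\tilde v=\nabla\tilde F$ are bounded. By interpolation, $\tilde A$ is $\frac12$-Hölder in $\sigma$ on a smaller ball. By continuity, the condition on $\tilde A(\sigma,0)$ therefore holds for $|\sigma-1|\le c$. Repeated Schauder estimates for $\mathcal A\tilde v_i=0$ bound all derivatives, after decreasing $c$.

**iii)** The function $F=-\partial_tv$ has a bounded integral over $[0,T/2]$, and $|\partial_tF|\le C/s$. So $F$ is bounded on $O$ for $t$ away from $T$.

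Let $\lambda$ be the largest eigenvalue of $A(t,x)$. By ii), $\nabla v$ changes by at least $\frac c2\sqrt{s\lambda}$ over the distance $c\sqrt{s/\lambda}$ in the corresponding direction. A bounded convex function is locally Lipschitz, so $\lambda$ is locally bounded. The bound on $F$ then bounds $a$, and ii) bounds the derivatives. Harnack's inequality gives the lower bound on $\rho(T/2,\cdot)$. ∎

### A.2 Proof of Proposition 3 [Differential Harnack inequality]

From (3) and $\partial_tF=-LF$,
$$P=L\ell-Lf+|\nabla f|_a^2,\qquad\partial_t(\ell-f)=P+|\nabla f|_a^2,\qquad\partial_tf+P=-Lf.\tag{A.2}$$
Let $\mathcal B=\partial_t-L+2\langle\nabla f,\nabla\cdot\rangle_a$. Differentiate the first identity in time, using $\partial_ta=D^2F=D^2f+D^2\ell$ and the other two identities. This gives
$$\mathcal BP=|D^2\ell|^2-|D^2f|^2+D^2F(\nabla f,\nabla f)+L|\nabla f|_a^2-2\langle\nabla f,\nabla Lf\rangle.$$
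Applying (A.1) with $w=f$, and writing $H=D^2f-N_f$, we get
$$\mathcal BP=|D^2\ell|_a^2+|H|_a^2.\tag{A.3}$$
In particular $\min_xP$ is nondecreasing in $t$.

We have $\operatorname{tr}H=Lf-\langle\nabla F,\nabla f\rangle$. Also $\langle\nabla\ell,\nabla f\rangle\le\frac14|\nabla F|^2$, since $F=\ell+f$. By Lemma 2,
$$\operatorname{tr}H-L\ell=-P-\langle\nabla\ell,\nabla f\rangle\ge-P-\frac d{2s}.$$
Therefore
$$\mathcal B(-P)\le-\frac1{2d}\Big(-P-\frac d{2s}\Big)_+^2.$$
For $t>\delta$, the function $\frac{2d}{t-\delta}+\frac d{2s}$ is a supersolution of this inequality. Letting $\delta\to0$ gives $-P\le\frac{2d}t+\frac d{2s}$.

Use this bound at time $2t/3$, and then the monotonicity of $\min_x P$:
$$-P(t,\cdot)\le\frac{3d}t+\frac d{2(T-2t/3)}\le\frac{9d}{2t}.$$
The remaining claims follow from (4) and (3). ∎

### A.3 Proof of Proposition 4 [Estimate up to the final time]

In this subsection functions are written in the variables $(s,x)$. The final time is then $s=0$, and $\Psi$ is nonincreasing in $s$. We measure the deviation from flatness by the scale invariant quantity
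$$\omega=\sqrt s\,\big(|\nabla F|_a+|\nabla\psi|_a\big)+s\big(|\partial_sF|+|\partial_s\psi|\big).$$

**Lemma 7 (Rigidity).** *Consider periodic solutions and points $(s_n,x_n)$ with $s_n\to0$. Suppose that $\Psi_n(s_n/\kappa,x_n)-\Psi_n(\kappa s_n,x_n)\to0$ for every $\kappa>1$. After rescaling at these points, $\tilde v_n\to\frac12|z|^2$ and $\tilde\ell_n\to0$ in $C^\infty_{\rm loc}((0,\infty)\times\mathbb R^d)$.*

*Proof.* Consider a ray $\Gamma=(\sigma_0,\infty)\times\{z_0\}$ on which $\tilde A_n$ and $\tilde a_n$ are locally bounded and $\tilde\psi_n\to0$ locally uniformly. The ray with $\sigma_0=0$ and $z_0=0$ qualifies, by the hypothesis and Lemma 2 ii).

Along a subsequence $\tilde A_n(\cdot,z_0)$ converges locally uniformly to some $A_\Gamma$. Put
$$\mathcal N=\{(\sigma,z):\ \sigma>\sigma_0,\ A_\Gamma(\sigma)(z-z_0,z-z_0)<c^2\sigma/4\}.$$
Lemma 2 ii) bounds the coefficients locally in $\mathcal N$. Since $\tilde\ell_n=\tilde\psi_n+\frac12\tilde F_n$ is locally bounded on $\Gamma$, Harnack's inequality bounds it locally in $\mathcal N$. A further subsequence therefore converges smoothly in $\mathcal N$.

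The limit has $P\ge0$, because $\tilde P_n\ge-Cs_n$. It has $\psi=0$ on $\Gamma$, so (4) gives $P=0$ and $\nabla f=0$ on $\Gamma$. By (A.3) and the strong maximum principle, $P=0$ in $\mathcal N$, and hence $D^2\ell=H=0$.

The equation $H=0$ is a linear ODE for $\nabla f$ along segments, so $\nabla f=0$ in $\mathcal N$. Thus $D^2F=0$, and $A$ does not depend on $\sigma$. In particular $A_\Gamma$ is constant and $\mathcal N$ is a union of rays. Letting $\sigma\to\infty$ in $|D^3v|_a^2\le2d/\sigma$ gives $D^3v=0$. So $A$, $F$ and $\ell$ are constant in $\mathcal N$.

For the first ray, the normalization at $(1,0)$ gives $A=I$ and $\ell=0$. Now fix $\sigma_0>0$. Each application of the argument extends this conclusion from a ray to all rays within distance $c\sqrt{\sigma_0}/2$. It therefore holds on $(\sigma_0,\infty)\times\mathbb R^d$. The limit is unique, so the whole sequence converges. ∎

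Arguing by contradiction, Lemma 7 has the following form. For every $\varepsilon>0$ there are $\kappa>1$ and $\delta>0$ such that
$$\kappa s\le\delta,\quad\Psi(s/\kappa,x)-\Psi(\kappa s,x)\le\delta\quad\Longrightarrow\quad\omega(s,x)+s|D^2F|_a(s,x)\le\varepsilon.\tag{A.4}$$

By a covering argument we may assume that $O$ is a ball. Let $O_1\subset O$ be a closed concentric ball containing $K$ in its interior.

**Step 1: the Hessian varies slowly.** By (b) and monotonicity, $\psi$ is bounded on $[0,T/2]\times O$, and the total variation of $\Psi(\cdot,x)$ is at most a constant $M'$. Hence
$$\int_0^{\delta/\kappa}\big(\Psi(s/\kappa,x)-\Psi(\kappa s,x)\big)\frac{ds}s\le2M'\log\kappa.$$
So the conclusion of (A.4) holds outside a subset of $(0,T/2]$ whose measure for $ds/s$ is at most $C_\varepsilon$. On that subset we use $s|D^2F|_a\le C$.

Integrating $\partial_sA=D^2F$, we obtain, for $x\in O$ and $0<s'\le s\le T/2$,
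$$C_\varepsilon^{-1}(s'/s)^\varepsilon A(s,x)\le A(s',x)\le C_\varepsilon(s/s')^\varepsilon A(s,x).\tag{A.5}$$
With (a), the matrix of the rescaling at $(s,x)$ satisfies
$$|E|\le C_\varepsilon s^{1/2-\varepsilon}.\tag{A.6}$$

**Step 2: all small scales are flat.** We claim that $\Psi(0,x)-\Psi(s,x)\to0$ as $s\to0$, uniformly over $x\in O_1$ and over all solutions satisfying (a)–(c).

Suppose not. Then there are solutions, points $x_n\in O_1$ and times $r_n\to0$ with
$$\Psi_n(0,x_n)-\Psi_n(r_n,x_n)\ge\eta>0.$$
The interval $[r_n,\sqrt{r_n}]$ contains a growing number of disjoint intervals $[s/\kappa_n,\kappa_ns]$, for some $\kappa_n\to\infty$. Since the total variation is bounded, we can choose $s_n\in[r_n,\sqrt{r_n}]$ satisfying the hypothesis of Lemma 7. Rescale at $(s_n,x_n)$. By monotonicity,
$$\liminf_n\tilde\psi_n(0,0)\ge\eta.\tag{A.7}$$

By (A.6), bounded sets of $z$ correspond to subsets of $O$ for large $n$. On such sets, for $0<\sigma\le1$, (A.5) and Lemma 7 give
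$$|\tilde a_n|\le C\sigma^{-\varepsilon},\qquad|\tilde F_n|\le C(1+|\log\sigma|),\qquad\tilde\rho_n=e^{\tilde\psi_n+\tilde F_n/2}\le C\sigma^{-d\varepsilon/2}.$$
For small $\varepsilon$, both $|\tilde F_n|$ and $\tilde\rho_n|\tilde a_n|$ are dominated by an integrable function of $\sigma$. Integrating the two equations (2) near $\sigma=0$ therefore extends the convergence of Lemma 7 to the final time:
$$\tilde\varphi_n\to\tfrac12|z|^2\ \text{ locally uniformly},\qquad\tilde\rho_n(0,\cdot)\to1\ \text{ in distributions}.$$
By (c) and (A.6), the oscillation of $\tilde\ell_n(0,\cdot)$ on bounded sets tends to zero. So $\tilde\ell_n(0,\cdot)\to0$ locally uniformly.

Monotonicity gives $\tilde\psi_n(0,\cdot)\ge\tilde\psi_n(1,\cdot)-o(1)\ge-o(1)$. Since $F=2\ell-2\psi$, it follows that $\det D^2\tilde\varphi_n\le1+o(1)$. Monge–Ampère measures are weakly continuous under local uniform convergence [26]. Hence $\det D^2\tilde\varphi_n\to1$ in $L^1_{\rm loc}$.

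Consider $w_n=\tilde k_n(0,\cdot)=\exp(2\tilde\psi_n-\tilde\ell_n)(0,\cdot)$ on the unit ball. It is bounded by a constant $M_1$ and tends to $1$ in measure. By (7) and (c), it satisfies $\tilde Lw_n\ge-Cs_n$.

Fix $\delta\le\frac14$. For $|p|\le\delta$, minimize
$$\tilde\varphi_n(z)-p\cdot z-\frac{w_n(z)}{8M_1}$$
over the closed unit ball. This function is at least $\frac18-o(1)$ on the boundary and at most $o(1)$ at the centre. So the minimizers are interior. Let $\mathcal C_n$ be the set of all of them as $p$ varies. Comparing with $z=0$ gives
$$w_n(0)\le w_n(z)+4M_1\delta^2+o(1)\qquad(z\in\mathcal C_n).$$

On $\mathcal C_n$ the Hessian of $\tilde\varphi_n-w_n/(8M_1)$ is nonnegative. By the arithmetic–geometric mean inequality, its determinant is at most
$$\det D^2\tilde\varphi_n\,\Big(1-\frac{\tilde Lw_n}{8M_1d}\Big)^d\le2.$$
The gradient of this function maps $\mathcal C_n$ onto $\{|p|\le\delta\}$. The area formula therefore bounds $|\mathcal C_n|$ below, independently of $n$.

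Since $w_n\to1$ in measure, $\limsup_n w_n(0)\le1+4M_1\delta^2$. As $\delta$ is arbitrary, $\limsup_n\tilde\psi_n(0,0)\le0$. This contradicts (A.7) and proves the claim.

By (A.4), $\omega\to0$ as $s\to0$, with the same uniformity. Fix $s_1\le T/4$ such that $\omega\le1$ on $(0,s_1]\times O_1$.

**Step 3: a rate.** We claim that
$$\Theta=\sup_{(0,s_1]\times O_1}\operatorname{dist}(x,\partial O_1)^{2\beta}\,s^{-\beta/2}\,\omega(s,x)$$
is uniformly bounded. For each solution the supremum is finite and attained, since $\omega=O(\sqrt s)$ by smoothness.

Suppose that $\Theta_n\to\infty$. Let $(s_n,x_n)$ be maximum points, and put $\delta_n=\omega_n(s_n,x_n)\le1$. Then
$$s_n\to0,\qquad\delta_n\to0,\qquad\delta_n\ge s_n^{\beta/2},\qquad\operatorname{dist}(x_n,\partial O_1)\ge s_n^{1/4}$$
for large $n$. Rescale at these points. Lemma 7 applies, by Step 2. By (A.6) with small $\varepsilon$, $|E_n|$ is negligible compared with both $\delta_n$ and $\operatorname{dist}(x_n,\partial O_1)$.

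Put $\hat F_n=\tilde F_n/\delta_n$ and $\hat\psi_n=\tilde\psi_n/\delta_n$. By maximality, on bounded sets and for large $n$,
$$\sqrt\sigma\big(|\nabla\hat F_n|_{\tilde a}+|\nabla\hat\psi_n|_{\tilde a}\big)+\sigma\big(|\partial_\sigma\hat F_n|+|\partial_\sigma\hat\psi_n|\big)\le4\sigma^{\beta/2}.\tag{A.8}$$
The left side equals $1$ at $(1,0)$.

Apply interior estimates to $\mathcal AF=0$ and to (4), whose quadratic term now carries the factor $\delta_n$. A subsequence converges smoothly for $\sigma>0$. By the bound on the time derivatives, it also converges locally uniformly up to $\sigma=0$. The limits satisfy (A.8) and
$$\partial_\sigma\hat F=\Delta\hat F,\qquad-\partial_\sigma\hat\psi=\Delta\hat\psi.$$

For $\sigma'<\sigma$, the maximum principle gives
$$\sup|\nabla\hat\psi(\sigma',\cdot)|\le\sup|\nabla\hat\psi(\sigma,\cdot)|\le4\sigma^{(\beta-1)/2}.$$
Letting $\sigma\to\infty$ shows that $\hat\psi$ is constant.

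At $\sigma=0$ we have $\hat F_n+2\hat\psi_n=2\tilde\ell_n/\delta_n$. By (c), the oscillation of this function on bounded sets is $O(|E_n|/\delta_n)$, which tends to zero. So $\hat F(0,\cdot)$ is constant. By (A.8), $\hat F$ is bounded on bounded time intervals, so uniqueness for the heat equation makes it constant. This contradicts the normalization at $(1,0)$.

**Step 4: conclusion.** We now have $\omega\le Cs^{\beta/2}$ near $K$, for small $s$. In the cylinders of Lemma 2 ii), this gives $|\tilde F|\le Cs^{\beta/2}$. Interior estimates for $\mathcal AF=0$ yield
$$|D^2F|_a\le Cs^{\beta/2-1},\qquad|D^3F|_a\le Cs^{(\beta-3)/2}.$$
The first bound is integrable in $s$. Since $\partial_sA=D^2F$, both $A$ and $a$ are bounded up to $s=0$. Integrating the second bound then gives $|D^3v|\le Cs^{(\beta-1)/2}$.

Thus $A$ and $\psi$ have space derivatives $O(s^{(\beta-1)/2})$ and time derivatives $O(s^{\beta/2-1})$. Comparing two points through the time $s+|x-y|^2$ gives the Hölder bounds in (8). For $s$ bounded away from zero, (8) follows from Lemma 2 and interior estimates for $\rho$. ∎

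### A.4 Proof of Lemma 5 [Higher regularity]

All statements are local in space and hold up to $t=T$. By (8), the quadratic term in (4) belongs to $L^p$ for every finite $p$. The coefficients $a$ are continuous, and (4) is a forward equation. The $L^p$ estimates give $\psi\in H^{1+\beta}$.

Suppose that $\psi\in H^{i+\beta}$ and $A\in H^{i-1+\beta}$ for some $1\le i\le j$. Then
$$\log\det D^2\varphi=2\ell(T,\cdot)-2\psi(T,\cdot)\in C^{i,\beta}.$$
Since $\varphi\in C^{2,\beta}$ and $D^2\varphi>0$, elliptic Schauder theory gives $\varphi\in C^{i+2,\beta}$.

The Schauder estimates for $\mathcal Av_l=0$ with final datum $\varphi_l$ give $A\in H^{i+\beta}$. The quadratic term in (4) is now in $H^{i-1+\beta}$, so $\psi\in H^{i+1+\beta}$. Induction on $i$ completes the proof. ∎

### A.5 Proof of Proposition 6 [A penalized periodic problem]

Let $\Lambda=m/\theta$ and write $\varphi=\frac\Lambda2|x|^2+u$. Let $\mu$ be the initial law. For $\tau\in[0,1]$, use the initial law $(1-\tau)\operatorname{Unif}(Q)+\tau\mu$, and consider
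$$\Phi(\tau,u)=\ell(T,\cdot)-\theta u-\tau g.$$
This is defined for periodic $u\in C^{4,\beta}$ with $D^2\varphi>0$, and takes values in $C^{2,\beta}$. We need a zero of $\Phi(1,\cdot)$. Zeros are smooth, by the iteration in A.4. For $\tau=0$, the constant $u=-\theta^{-1}\log|Q|$ is a zero.

**Openness.** By the implicit function theorem and Schauder theory, $v\in H^{4+\beta}$ depends smoothly on $u$. The coefficients are smooth for $t\le T/2$, so the smooth function $\rho(T/2,\cdot)$ depends smoothly on $(\tau,u)$.

By (4), $q=e^\psi$ solves the linear equation
$$\partial_tq=Lq-\langle\nabla F,\nabla q\rangle_a+\tfrac14|\nabla F|_a^2\,q,$$
whose coefficients are in $H^{1+\beta}$. Hence $\psi(T,\cdot)\in C^{3,\beta}$ depends smoothly on $(\tau,u)$. Since $\ell=\frac12F+\psi$, the derivative $D_u\Phi$ is the sum of the invertible operator $\frac12L-\theta$ and a compact operator. It is Fredholm of index zero.

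Let $\eta_T$ be in its kernel, and extend it by $\mathcal A\eta=0$. Denote by $a^\varepsilon,\rho^\varepsilon$ the objects associated with $u+\varepsilon\eta_T$. The derivative of $a^\varepsilon$ at $\varepsilon=0$ is $-a\,D^2\eta\,a$, and that of $\rho^\varepsilon(T,\cdot)$ is $\theta\eta_T\rho(T,\cdot)$. We have
$$\int_Q\eta_T\,(\rho^\varepsilon-\rho)(T,\cdot)=\int_0^T\!\!\int_Q\rho^\varepsilon\,(a^\varepsilon-a)^{ij}\eta_{ij}.$$
Differentiating at $\varepsilon=0$ gives
$$\theta\int_Q\eta_T^2\,\rho(T,\cdot)=-\int_0^T\!\!\int_Q\rho\,|D^2\eta|_a^2\le0.$$
So $\eta_T=0$, and $D_u\Phi$ is invertible. The set of solvable $\tau$ is open.

**Closedness.** Let $u$ be a zero of $\Phi(\tau,\cdot)$. Periodicity and $D^2u>-\Lambda I$ bound $\nabla u$. The identity $\int_Qe^{\tau g+\theta u}=1$ then bounds $u$. Comparison with the solutions $\frac\Lambda2|x|^2+sd\log\Lambda+\text{const}$ bounds $v$ locally. Lemma 2 iii) gives (a) and the first half of (b).

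The function $\ell(T,\cdot)=\tau g+\theta u$ is bounded and Lipschitz. There is $c_1>0$ with $D^2(\tau g)\le(m-c_1)I$ for all $\tau\in[0,1]$. Therefore
$$L\ell(T,\cdot)\le\theta d-c_1\operatorname{tr}a,$$
which gives (c).

At a maximum point of $k(T,\cdot)$ we have $Lk\le0$, so (7) bounds $\operatorname{tr}a$ at that point. Hence $k(T,\cdot)\le C$, which gives the second half of (b).

Proposition 4 and Lemma 5 now bound $u$ in every $C^j$, and bound $D^2\varphi$ from below, uniformly in $\tau$. The set of solvable $\tau$ is therefore closed, and it contains $\tau=1$. ∎
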